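\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}[theorem]{Informal Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{openquestion}[theorem]{Open Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\wmin}{w_{\min}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\iprod}[1]{\langle #1\rangle}
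\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\adj}{adj}

\title{On Learning Mixtures of Arbitrary Gaussians\\ with Affinely Independent Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study parameter estimation for mixtures of $k$ Gaussians in $\R^d$ whose covariance matrices are unknown, unequal and arbitrary. In the worst case this takes a number of samples exponential in $k$. For spherical components, Hsu and Kakade [ITCS 2013] showed that the problem becomes polynomial once the means are linearly independent. For general components, as far as we know, no subexponential bound was available under this assumption, for either time or samples.

We show that the problem can be solved in quasi-polynomial time, and not in polynomial time. Normalize the means and covariances to have norm at most $1$, and suppose that each mean is at distance at least $\sigma$ from the affine hull of the others.
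\begin{itemize}
\item All weights, means and covariances can be estimated to accuracy $\delta$ with
$\exp(\log^{O(1)}(dk/\sigma\wmin))/\delta^2$ time and samples. The guarantee holds for every such mixture. The components may overlap almost completely, and no parameter is assumed to be random or generic.
\item No algorithm succeeds with $\poly(k,d,1/\sigma,1/\delta)$ samples, even for equal weights and nearly spherical covariances.
\end{itemize}
More generally, if the components are distinct and their means can be split into $r$ independent groups, the exponent of the running time grows only polynomially with $r$. The main step is to prove that the moment generating functions of the components remain robustly independent after they are multiplied by polynomials and truncated at polylogarithmic degree.
\end{abstract}

\section{Introduction}

A mixture of $k$ Gaussians in $\R^d$ is a distribution
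\[
\sum_{j=1}^k w_j\, N(\mu_j,\Sigma_j),
\]
with weights $w_j\ge \wmin$ summing to $1$, means $\mu_j\in\R^d$ and positive semidefinite covariances $\Sigma_j$. Given independent samples, we wish to recover all the triples $(w_j,\mu_j,\Sigma_j)$ to accuracy $\delta$. Our interest is in large $k$. Some assumption is then unavoidable, since $\exp(\Omega(k))$ samples can be necessary even on the line~\cite{MV10}.

For spherical components, two kinds of assumption on the means are well understood. The first is pairwise separation. Regev and Vijayaraghavan~\cite{RV17} showed that the threshold for polynomial sample complexity is of order $\sqrt{\log k}$ standard deviations, and efficient algorithms at or near this threshold followed (see Section~\ref{sec:prior}). The second is general position. Hsu and Kakade~\cite{HK13} gave a polynomial time algorithm for linearly independent means, and it applies even when the distances between the means are polynomially smaller than the noise.

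Much less is known for general covariances. Separation alone does not help: there are mixtures with almost disjoint components on which statistical query algorithms need $d^{\Omega(k)}$ time~\cite{DKS17}. The means in these ``parallel pancakes'' lie on a line, which suggests assuming general position. However, an unknown covariance contributes to every moment of order at least two, and the $k$ covariances have far more degrees of freedom than the means. They can be chosen, after the means, to hide them. Previous algorithms for large $k$ avoid this by restricting the covariances, by requiring them to be random, or by requiring the means to be far apart compared with the noise.

\begin{question}\label{q:main}
How much time and how many samples are needed to learn a mixture of $k$ Gaussians with independent means, if nothing is assumed about the covariances beyond a bound on their norm?
\end{question}

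\subsection{Our Results}

We scale the data so that $\norm{\mu_j}\le 1$ and $\Sigma_j\preceq I$. The means are \emph{$\sigma$-independent} if each of them is at distance at least $\sigma$ from the affine hull of the others. One should think of $\sigma$ as $1/\poly(d,k)$. Our first result is that the theorem of Hsu and Kakade does not extend to general covariances.

\begin{itheorem}[Lower Bound]\label{ithm:lb}
For each large $k$ and all sufficiently small $\sigma$, estimating the means of a uniform mixture of $k$ Gaussians in $\R^k$ with $\sigma$-independent means, to accuracy $\delta=\sigma^{3/2}$, requires $(1/\sigma)^{\Omega(\sqrt{\log k})}$ samples.
\end{itheorem}

The formal statement is Theorem~\ref{thm:lb}. Our main result is that the covariances can do only quasi-polynomial harm.

\begin{itheorem}[Quasi-Polynomial Algorithm]\label{ithm:main}
There is an algorithm that, given samples from any mixture of $k$ Gaussians in $\R^d$ with $\sigma$-independent means, estimates all its parameters to accuracy $\delta$. Its time and sample complexity is
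\[
\exp\Big(\log^{O(1)}\frac{dk}{\sigma\wmin}\Big)\cdot\frac1{\delta^2}.
\]
\end{itheorem}

The hypothesis concerns the means only. The covariances may be singular, may coincide, and may depend on the means in any way. For example, if $d\ge k$ and the means receive an inverse polynomial Gaussian perturbation, then with high probability the theorem applies to all choices of covariances at once.

Affine independence forces $k\le d+1$. The algorithm needs less, and its cost degrades gradually as the means become dependent.

\begin{itheorem}[Partially Independent Means]\label{ithm:r}
Suppose that the components differ pairwise by at least $\sigma$ in their parameters, and can be split into $r$ groups, each with $\sigma$-independent means. Then the same conclusion holds with complexity $\exp\big((r+\log\frac{dk}{\sigma\wmin})^{O(1)}\big)/\delta^2$. The algorithm is not told the groups.
\end{itheorem}

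See Theorem~\ref{thm:main} for the formal statement. Every mixture with distinct components is covered for some $r\le k$. The one-dimensional examples of~\cite{MV10} have $r=\Theta(k)$, so the exponent must grow polynomially with $r$. Thus exponential hardness arises only when many means lie close to an affine subspace whose dimension is far smaller than their number. The constants in our exponents are large, and we have not tried to optimize them.

\paragraph{Robust independence.}
The upper bounds rest on the following structural statement (Proposition~\ref{prop:indep}).

\begin{itheorem}[Independence over Polynomials]\label{ithm:indep}
Let the means be $\sigma$-independent, and let $f_1,\dots,f_k$ be the moment generating functions of the components after a random projection to logarithmic dimension. If $p_1,\dots,p_k$ are polynomials of degree at most $s$ and one of them has norm $1$, then $\sum_j p_jf_j$ has a Taylor coefficient of inverse quasi-polynomial size in degree at most $\poly(s,\log(dk/\sigma))$. Here $s$ may be any polylogarithmic number.
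\end{itheorem}

The case $s=2$ says that the map from parameters to low-order moments has a well-conditioned Jacobian. Larger values of $s$ are what allow us to find the components without an initializer. For spherical Gaussians, it is enough that some tensor power of the means be independent. Our proof does not reach that case.

\begin{openquestion}
Suppose that the tensors $\mu_j^{\otimes \ell}$ are robustly linearly independent for a constant $\ell$. Can the mixture be learned in quasi-polynomial time for all covariances?
\end{openquestion}

\subsection{Prior Work and Comparison of Results}\label{sec:prior}

\paragraph{Separation-based results.}
For spherical components, a line of work beginning with~\cite{Das99,VW04} led to the statistical threshold of~\cite{RV17}. The threshold was reached in quasi-polynomial time in~\cite{HL18,KSS18,DKS18}. Liu and Li~\cite{LL22} obtained polynomial time at separation $(\log k)^{1/2+c}$. Diakonikolas and Kane~\cite{DK24} obtained it at the optimal order when all pairwise distances are comparable.

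For general covariances, the closest result of this kind is due to Brubaker and Vempala~\cite{BV08}. They need a $(k-1)$-dimensional subspace in which, along every direction, the variance within components is only a $\poly(\wmin/k)$ fraction of the total. This asks for affinely independent means whose margin is polynomially \emph{larger} than the noise. We allow it to be polynomially \emph{smaller}, at the price of quasi-polynomial time. The quasi-polynomial algorithms of~\cite{HL18,KSS18} allow general covariances, but need separation larger than the greatest standard deviation. The one of Buhai and Steurer~\cite{BS23} needs a common covariance. All of these algorithms cluster the samples, which is impossible in most of our regime.

\paragraph{Moment-based methods.}
Arbitrary mixtures can be learned in polynomial time for fixed $k$~\cite{MV10,BS10}, with a dependence on $k$ that is at least exponential. To our knowledge, nothing better than exponential was known in the setting of Question~\ref{q:main}. Tensor methods give polynomial time for spherical or axis-aligned components whose means are in general position or smoothed~\cite{HK13,BCMV14,ABGRV14}.

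Ge, Huang and Kakade~\cite{GHK15} learn general Gaussians in polynomial time when $d=\Omega(k^2)$ and the parameters, including the covariances, are randomly perturbed. Garg, Kayal and Saha~\cite{GKS20} and Bafna, Hsieh, Kothari and Xu~\cite{BHKX22} recover polynomially many centered components from their moments, when the covariances are generic or random. Those algorithms are faster than ours, and they draw their power from the genericity of the covariances. We assume none.

\paragraph{Lower bounds.}
The statistical query bound of~\cite{DKS17} has a cryptographic counterpart~\cite{BRST21}. Both use collinear means. The sample lower bounds of~\cite{MV10,RV17} place many means in a space of low dimension. In Theorem~\ref{thm:lb} the means are almost orthogonal.

\paragraph{Other related work.}
For identity covariances, density estimation needs no assumption on the means. It was achieved in quasi-polynomial time by Diakonikolas and Kane~\cite{DK20}, and recently in polynomial time by Do and Dao~\cite{DD26}. From~\cite{DK20} we take the plan of learning equations satisfied by the components, listing their approximate solutions, and running a convex program over the list.

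\subsection{Overview of Techniques}

\paragraph{Lower bound.}
We begin with two mixtures that differ in one mean. The difference in their low-order moments can be cancelled by adding helper components with suitable covariances and perturbing the helpers slightly. Each helper needs a new direction for its mean, and this creates a new error. If the means are much shorter than the scale on which the covariances vary, the new error is much smaller than the old one, and we repeat.

\paragraph{Iterative algorithm.}
After a random projection to logarithmic dimension, we can list all single Gaussians on a fine grid. The task is to decide which $k$ of them are present. We compute the linear differential equations with polynomial coefficients that are satisfied by the moment generating function $F=\sum_j w_jf_j$. By Informal Theorem~\ref{ithm:indep}, each $f_j$ satisfies them too. Other Gaussians may also do so, but a dimension count shows that they add at most $k/9$ dimensions to the span of the $f_j$. A second count shows that some true component is then needed in every representation of $F$ by these solutions. A convex program detects such a component, and we continue with the rest. Finally, as in~\cite{RV17}, Newton's method turns coarse estimates into accurate ones.

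\paragraph{Robust independence.}
Suppose that $\sum_j p_jf_j$ nearly vanishes to high order for a typical projection. Differentiating with respect to the projection gives more relations. We show that they have full rank by evaluating their coefficients very far from the origin, where a polynomial varies much more slowly than an exponential. There, the independence of the means lets a first-order operator remove a constant fraction of the components while keeping any chosen one. The polynomial multiples of these relations then fill almost the whole space of tuples $(p_1,\dots,p_k)$ of a larger degree.

On the other hand, an inverse polylogarithmic fraction of that space contains no relation. The reason is that the projected means carry independent randomness, while $n$ Gaussians in low dimension have few parameters and can account for only $n\cdot\mathrm{polylog}$ of them. To ignore the covariances here, we use that $f_j(x)f_j(\im x)$ does not depend on $\Sigma_j$. The two counts contradict each other.

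The dimension counts are in the spirit of shifted partial derivatives~\cite{Kay12,GKS20} and of the counting of annihilators for D-finite series~\cite{Lip88}.

\section{Preliminaries}\label{sec:prelim}

We write $q_j(y)=\iprod{\mu_j,y}+\frac12y^T\Sigma_jy$, so that the mixture has moment generating function $\sum_jw_je^{q_j}$. Logarithms are natural unless a base is shown.

\begin{definition}[$(r,\sigma)$-independent mixtures]
Let $0<\sigma\le1$. A mixture with $\norm{\mu_j}\le1$ and $0\preceq\Sigma_j\preceq I$ is \emph{$(r,\sigma)$-independent} if
\begin{enumerate}
\item[(i)] $[k]$ can be partitioned into at most $r$ groups such that each mean is at distance at least $\sigma$ from the affine hull of the other means of its group, and
\item[(ii)] $\norm{\mu_i-\mu_j}+\norm{\Sigma_i-\Sigma_j}_F\ge\sigma$ for all $i\ne j$.
\end{enumerate}
For $r=1$, condition (ii) follows from (i).
\end{definition}

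\paragraph{Moderate quantities.}
Let $\Lambda$ be the least integer exceeding both $r+\log(2dk/\sigma\wmin)$ and a large absolute constant. A quantity is \emph{moderate} if it is at most $\exp(\Lambda^C)$ for an absolute constant $C$. A moderate quantity raised to the power $\Lambda^{O(1)}$ is still moderate. We write $a\lesssim a'$ if $a\le Ka'$ for a moderate $K$, and $O^*(a)$ for a quantity of norm $\lesssim a$. The letters $\kappa,\eta,\eps,\theta,\delta$ denote small parameters, and \emph{hidden factors never depend on them}. ``Small enough'' means smaller than the inverse of a suitable moderate number.

\paragraph{Polynomials and norms.}
Put $b=\Lambda$. Let $\cP_t$ be the space of real polynomials of degree at most $t$ in $x\in\R^b$. All degree bounds in $x$ will be $\Lambda^{O(1)}$, so $\dim\cP_t=\binom{b+t}{b}$ is moderate. A \emph{quadratic} is a polynomial of degree at most $2$ with no constant term.

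For a polynomial, a tuple or matrix of polynomials, or a differential operator, $\norm{\cdot}$ is the Euclidean norm of the coefficients. For a power series, $\norm{f}_t$ is the norm of its truncation at degree $t$, and $\dist_t$ is the corresponding distance. Multiplication, differentiation, and translation by a vector of moderate length all have moderate norm on $\cP_t$. If $\phi$ is a quadratic of moderate norm, then $\norm{e^{\pm\phi}}_t$ is moderate.

We use the bilinear pairing $[h,f]=(h(\partial)f)(0)=\sum_\alpha\alpha!\,h_\alpha f_\alpha$. Suppose that series $g_1,\dots,g_n$ satisfy $\norm{c}\le\Gamma\norm{\sum_lc_lg_l}_t$ for all $c\in\R^n$. Then they have \emph{dual polynomials} $h_1,\dots,h_n\in\cP_t$, with $\norm{h_l}\le\Gamma$ and $[h_l,g_{l'}]=\I[l=l']$.

\subsection{Polynomials at Typical Points}

\begin{definition}[Steady maps]
A polynomial map $\pi:\R^N\to\R^n$ is \emph{$\rho$-steady} at $z\in\R^N$ if $\norm{\pi(z')}_\infty\le2\norm{\pi(z)}_\infty$ for all $z'\in\Cx^N$ with $\norm{z'-z}\le\rho$.
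\end{definition}

The next lemma is a variant of Kane's relative anti-concentration bound~\cite{Kan14}. We prove it in Appendix~\ref{app:steady}. The radius it gives does not depend on the coefficients of $\pi$.

\begin{lemma}\label{lem:steady}
Let $\pi:\R^N\to\R^n$ have degree at most $D$, with $D\ge1$. Let $z$ have independent coordinates with densities at most $1/\rho_0$. With probability at least $1-\gamma$, the map $\pi$ is $\rho$-steady at $z$, where
$\rho=\gamma\rho_0/(8N^2D^3\lceil\log_2 2n\rceil^3)$.
\end{lemma}

Suppose that $\pi$ has degree at most $D$ and is $\rho$-steady at $z$. The Schwarz lemma, Cauchy's estimates and the maximum principle give the following.
\begin{enumerate}
\item[(S1)] Within distance $\rho/8$ of $z$ we have $\norm{\pi(z')-\pi(z)}_\infty\le\frac12\norm{\pi(z)}_\infty$.
\item[(S2)] Within distance $\rho/2$ of $z$, derivatives of order $t\ge1$ in unit directions are at most $2(2t/\rho)^t\norm{\pi(z)}_\infty$.
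\item[(S3)] For all $z'\in\Cx^N$ we have $\norm{\pi(z')}_\infty\le2\max\{1,\norm{z'-z}/\rho\}^D\norm{\pi(z)}_\infty$.
\end{enumerate}
Applying Lemma~\ref{lem:steady} to the real and imaginary parts of a polynomial, and then (S3) on the unit polydisc, we also get:
\begin{enumerate}
\item[(S4)] Let $p$ be a real or complex polynomial in $x$ of degree $\Lambda^{O(1)}$. Let $z\sim N(\bar z,\varsigma^2I_b)$, where $\norm{\bar z},\varsigma,1/\varsigma$ and $1/\gamma$ are moderate. Then $|p(z)|\gtrsim\norm p$ with probability at least $1-\gamma$. In particular, $\norm{pp'}\gtrsim\norm p\norm{p'}$ for any two such polynomials.
\end{enumerate}

We also need Warren's bound, in the form that allows zero signs.

\begin{fact}[\cite{War68,PR93}]\label{fact:warren}
A list of $n$ real polynomials of degree at most $D$ in $N$ variables takes at most $(24Dn)^N$ sign patterns in $\{-,0,+\}^n$.
\end{fact}

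\subsection{Matrices of Polynomials}

In the next two lemmas, $n$ is moderate and $\cN$ is an $n\times n$ matrix with entries in $\cP_s$.

\begin{lemma}\label{lem:inject}
Suppose that $\norm\cN\le\Gamma$, and that $\cN(x_0)=I$ at a point $x_0$ of moderate norm. Then $\norm c\lesssim\Gamma^t\norm{\cN c}$ for all $c\in\cP_t^n$.
\end{lemma}
\begin{proof}
Translate $x_0$ to the origin. Then $I-\cN$ has no constant term, so $c$ is the truncation at degree $t$ of $\sum_{a=0}^t(I-\cN)^a\cdot\cN c$.
\end{proof}

\begin{lemma}[Counting]\label{lem:count}
Let $S\ge s$. Let $\Phi$ be a linear map from $\cP_S^n$ to a Euclidean space, with at least $\beta n\dim\cP_S$ singular values of size at least $\alpha$. Let $Z$ be a subspace such that
\[
\dist(\Phi(\cN c),Z)<\alpha\norm{\cN c}\qquad\text{for all nonzero }c\in\cP_{S-s}^n.
\]
Then $\dim Z\ge(\beta-bs/S)\,n\dim\cP_S$.
\end{lemma}
\begin{proof}
The strict inequality makes $c\mapsto\cN c$ injective. Its image has codimension at most $(bs/S)\,n\dim\cP_S$ in $\cP_S^n$, because
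\[
\frac{\dim\cP_{S-s}}{\dim\cP_S}=\prod_{a=1}^b\Big(1-\frac{s}{S+a}\Big)\ge1-\frac{bs}S.
\]
So the image contains a subspace $V$, of at least the claimed dimension, on which $\norm{\Phi p}\ge\alpha\norm p$. No nonzero vector of $\Phi(V)$ is orthogonal to $Z$. Hence $\dim Z\ge\dim V$.
\end{proof}

\section{Lower Bounds with Independent Means}\label{sec:lb}

\begin{theorem}\label{thm:lb}
Let $T\ge2$ and $k\ge2^{4T^2}$ be integers. There is a constant $C_k$ such that for all sufficiently small $t>0$, there are two uniform $(1,t^2/4)$-independent mixtures of $k$ Gaussians in $\R^k$ with the following properties. Their total variation distance is at most $C_kt^{T+1}$, and some mean of the first is at distance at least $t^3/2$ from every mean of the second.
\end{theorem}

With $\sigma=t^2/4$ and $\delta=\sigma^{3/2}=t^3/8$, an estimator of accuracy $\delta$ distinguishes the two mixtures. It therefore needs $\Omega_k(t^{-T-1})$ samples. Since $T$ is arbitrary, no bound polynomial in $k,d,1/\sigma,1/\delta$ is possible.

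\begin{proof}
We construct pairs of polynomials
\[
\phi_j=tx_j+Q_j,\qquad \phi'_j=\phi_j+t^{l_j}P_j\qquad(l_j\ge2).
\]
Here $x_j$ is a variable introduced for the $j$th pair, $Q_j$ is a homogeneous quadratic form, and $P_j$ is a quadratic. The polynomials $Q_j$ and $P_j$ do not depend on $t$, and together they involve at most $T$ variables. We want
\[
\Delta(x;t)=\sum_j\big(e^{\phi'_j}-e^{\phi_j}\big)
\]
to have no monomial $t^lx^\alpha$ with both $l\le T$ and $|\alpha|\le T$.

Fix a set of at most $T$ variables, and work modulo terms of degree above $T$. The span of the series $Pe^Q$ in these variables contains every $PQ^a$, as we see by rescaling $Q$. By polarization it contains every product $PQ^{(1)}\cdots Q^{(a)}$, and hence every nonconstant monomial. So each polynomial in these variables with no constant term is a sum of at most $\binom{2T}{T}\le4^T$ series $Pe^Q$.

Start with $Q_1=0$, $P_1=x_1$ and $l_1=2$. For $l=2,\dots,T$, suppose that we have $n$ pairs and that the powers of $t$ below $l$ have been dealt with. Each pair involves at most $T+1$ variables, and a monomial of degree at most $T$ involves at most $T$. So the coefficient of $t^l$ in $-\Delta$, truncated at degree $T$, is a sum of at most $(T+1)n$ polynomials, each in at most $T$ variables and with no constant term. Write each of them as a sum of series $Pe^Q$. For each such series add a pair with $P_j=P$, $Q_j=Q$ and $l_j=l$. This pair contributes $t^lPe^Q+O(t^{l+1})$ to $\Delta$, so the power $t^l$ is cancelled. The number of pairs grows by a factor of at most $1+(T+1)4^T\le2^{4T}$. At the end, add pairs with $P_j=Q_j=0$ until there are exactly $k$.

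Take the uniform mixtures whose components have moment generating functions $e^{\norm x^2/2+\phi_j(tx)}$ and $e^{\norm x^2/2+\phi'_j(tx)}$, respectively. All covariances are $I+O(t^2)$. The means are $t^2e_j$ in the first mixture and $t^2e_j+O(t^3)$ in the second, and the two means with $j=1$ differ by $t^3e_1$.

The difference of the densities is a smooth function of $t$ near $0$, with values in $L^1$. Its Fourier transform at $\xi$ is $\frac1ke^{-\norm\xi^2/2}\Delta(\im t\xi;t)$, which is $O(t^{T+1})$ for each $\xi$. So its derivatives in $t$ of order at most $T$ vanish at $0$, and its $L^1$ norm is $O(t^{T+1})$. Scaling both mixtures by $1/2$ gives the theorem.
\end{proof}

\section{An Iterative Algorithm for Arbitrary Covariances}\label{sec:alg}

\begin{theorem}\label{thm:main}
There are a universal constant $C$ and an algorithm with the following guarantee. The algorithm is given $k,r,\sigma,\wmin$, an accuracy $\delta\in(0,1)$, and samples from an $(r,\sigma)$-independent mixture of $k$ Gaussians in $\R^d$. It uses at most
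\[
\exp\Big(\Big(r+\log\frac{2dk}{\sigma\wmin}\Big)^C\Big)\cdot\frac1{\delta^2}
\]
samples and arithmetic operations. With probability at least $0.99$ its output satisfies, after relabeling,
\[
|\hat w_j-w_j|+\norm{\hat\mu_j-\mu_j}+\norm{\hat\Sigma_j-\Sigma_j}_F\le\delta\qquad\text{for all }j\in[k].
\]
\end{theorem}

We first replace each sample $X$ by $(X,1)$. If $\sum_jc_j(\mu_j,1)=(z,a)$ with $j$ ranging over one group, then subtracting the average from $c$ shows that $\sigma\norm c_\infty\le\norm z+2|a|$. So the new means of each group form a matrix with least singular value at least $\sigma'=\sigma/3k$. From now on, $X$, $d$, $\mu_j$, $\Sigma_j$ and $q_j$ refer to the extended mixture.

Let $B$ be a $d\times b$ matrix of independent standard Gaussians, and put
\[
\phi_j(x)=q_j(Bx),\qquad f_j=e^{\phi_j},\qquad F=\sum_jw_jf_j=\E\, e^{\iprod{B^TX,x}}.
\]
We prove the following proposition in Section~\ref{sec:indep}. It is the only way in which the algorithm uses the hypothesis on the means.

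\begin{proposition}\label{prop:indep}
Fix a constant $c$, and let $\Lambda$ be large in terms of $c$. Let $1\le s\le\Lambda^c$ and $T(s)=s^4\Lambda^{48}$. With probability at least $0.999$ over $B$,
\begin{equation}\label{eq:indep}
\norm p\lesssim\Big\|\sum_{j=1}^kp_jf_j\Big\|_{T(s)}\qquad\text{for all }p\in\cP_s^k.
\end{equation}
The exponent in the hidden factor depends only on $c$.
\end{proposition}

\subsection{Description of the Algorithm}

We use the degrees
\[
T_1=T(2),\quad S=4b(T_1+4),\quad T_2=T(S),\quad m=T_1+T_2+1,\quad s=10bm,\quad T_3=T(6s).
\]
We assume that \eqref{eq:indep} holds for the three degrees $2$, $S$ and $6s$, and that $\norm B\le e^\Lambda$. This has probability at least $0.996$. Choose a large enough moderate number $K$, and then a small enough $\kappa$ with $1/\kappa$ moderate. Set $\eta=\kappa^{2s+4}$.

The \emph{net} consists of all quadratics whose coefficients are multiples of $\eta$ of size at most $e^{3\Lambda}$. It has moderate size, and each $\phi_j$ is within $O^*(\eta)$ of it. Let $\cL$ be the space of operators $L=\sum_{|\alpha|\le m}c_\alpha(x)\partial^\alpha$ with $c_\alpha\in\cP_s$. For a quadratic $\phi$, write
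\[
L\{\phi\}=e^{-\phi}Le^{\phi}\in\cP_{s+m}.
\]
For a monomial $u$ of degree at most $2$ in $d$ variables, let $F_u=\E[u(X)e^{\iprod{B^TX,x}}]$. Thus $F_1=F$.

\medskip\hrule\medskip
\noindent\textbf{Algorithm for Learning the Components One at a Time}
\begin{enumerate}
\item Compute empirical estimates with $\norm{\hat F_u-F_u}_{T_3+m}\le\eta\delta$ for all $u$. Write $\hat F=\hat F_1$.
\item Start with an empty list $\cA$ of quadratics, and repeat the following $k$ times. Here $Z_t=\sum_{\phi\in\cA}\cP_te^\phi$.
\begin{enumerate}
\item Let $Y$ be the set of all $\phi$ in the net such that
\[
\norm{L\{\phi\}}^2\le K^2\big(\dist_{T_3}(L\hat F,Z_{6s})^2+\eta^2\norm L^2\big)\qquad\text{for all }L\in\cL.
\]
\item Find $\phi\in Y$ such that
\[
\dist_m\Big(\hat F,\ \conv\big(\{0\}\cup\{e^{\phi'}:\phi'\in Y,\ \norm{\phi'-\phi}>\kappa\}\big)+Z_4\Big)>\kappa^2,
\]
and append it to $\cA$.
\end{enumerate}
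\item Refine $\cA$ by Newton's method, and recover the parameters in $\R^d$ by least squares (Section~\ref{sec:finish}).
\end{enumerate}
\hrule\medskip

Each test in Step 2(a) compares two quadratic forms, and each test in Step 2(b) is a convex quadratic program. All have moderate size. The analysis below leaves room to compute them only up to a factor of $2$.

\subsection{Analysis of One Round}

We maintain the invariant that the entries of $\cA$ are within $2\kappa$ of the $\phi_j$ for distinct indices $j$. Call these entries $\hat\phi_j$, and let $U\ne\emptyset$ be the set of the remaining indices.

Since $\kappa$ is small enough, \eqref{eq:indep} stays true when $f_j$ is replaced by $e^{\hat\phi_j}$ for $j\notin U$. So for $t\in\{2,S,6s\}$,
\begin{equation}\label{eq:mod}
\norm p\lesssim\dist_{T(t)}\Big(\sum_{j\in U}p_jf_j,\ Z_t\Big)\qquad\text{for all }p\in\cP_t^U.
\end{equation}
For $j\notin U$, write $f_j=e^{\phi_j-\hat\phi_j}e^{\hat\phi_j}$, and expand the first factor up to the $n$th power of $\phi_j-\hat\phi_j$. For $n\le2s+3$ this gives
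\begin{equation}\label{eq:found}
\dist_{T_3+m}\Big(\hat F-\sum_{j\in U}w_jf_j,\ Z_{2n}\Big)\lesssim\kappa^{n+1}.
\end{equation}
Because of \eqref{eq:found}, errors do not accumulate from round to round.

\begin{lemma}\label{lem:cand}
For each $j\in U$, the net point nearest to $\phi_j$ belongs to $Y$. Moreover, if $L\in\cL$ satisfies $L\{\phi_j\}=0$ for all $j\in U$, then $\norm{L\{\phi\}}\lesssim\eta\norm L$ for all $\phi\in Y$.
\end{lemma}
\begin{proof}
Apply $L$ to \eqref{eq:found} with $n=2s+3$. Since $LZ_{4s+6}\subseteq Z_{6s}$,
\[
\dist_{T_3}\Big(L\hat F-\sum_{j\in U}w_jL\{\phi_j\}f_j,\ Z_{6s}\Big)\lesssim\eta\norm L.
\]
The second claim follows at once. By \eqref{eq:mod} we also get $\norm{L\{\phi_j\}}\lesssim\dist_{T_3}(L\hat F,Z_{6s})+\eta\norm L$. Rounding $\phi_j$ changes the left side by $O^*(\eta\norm L)$. This proves the first claim if $K$ is large enough.
\end{proof}

The set $Y$ may contain many false candidates, but together they span few new dimensions.

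\begin{lemma}\label{lem:few}
There is a set $Y_0\subseteq Y$ with $|Y_0|\le|U|/9$ such that, for every $\phi\in Y$,
\[
\dist_m\big(e^\phi,\ \mathrm{span}(\{f_j:j\in U\}\cup\{e^{\phi'}:\phi'\in Y_0\})\big)\le\kappa^2.
\]
\end{lemma}
\begin{proof}
For $Y_0\subseteq Y$, list the series $f_j$ ($j\in U$) and $e^{\phi'}$ ($\phi'\in Y_0$) as $g_1,\dots,g_n$. Choose $Y_0$ to maximize $\kappa^{-2|Y_0|}$ times the $n$-dimensional volume spanned by their truncations at degree $m$. Adding an element cannot increase this quantity, which gives the distance bound. Removing one cannot increase it either. So each $e^{\phi'}$ with $\phi'\in Y_0$ is at distance at least $\kappa^2$ from the span of the other $g_l$. Together with \eqref{eq:mod}, this gives $\norm c\lesssim\kappa^{-2}\norm{\sum_lc_lg_l}_m$ for $c\in\R^n$.

Let $h_1,\dots,h_n\in\cP_m$ be dual polynomials, and let $\cN_{ll'}=g_l^{-1}h_{l'}(\partial)g_l$. Then $\cN(0)=I$ and $\norm\cN\lesssim\kappa^{-2}$. For $c\in\cP_s^n$, put $L_c=\sum_lc_l(x)h_l(\partial)\in\cL$. The entries of $\cN c$ are $g_l^{-1}L_cg_l$.

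Suppose that $n\dim\cP_s>|U|\dim\cP_{s+m}$. Then some $c\ne0$ has $L_c\{\phi_j\}=0$ for all $j\in U$. By Lemmas~\ref{lem:inject} and~\ref{lem:cand},
\[
\norm c\lesssim\kappa^{-2s}\norm{\cN c}\lesssim\kappa^{-2s}\eta\norm{L_c}\lesssim\kappa^2\norm c,
\]
which is impossible. Therefore $n/|U|\le(1+m/s)^b\le e^{1/10}<10/9$.
\end{proof}

Next we show that so few Gaussians cannot interfere with all the true components. Let
\[
W=Z_4+\sum_{\phi\in Y_0}\cP_1e^\phi.
\]

\begin{lemma}\label{lem:standout}
There is an index $i\in U$ such that $\norm{p_i}\lesssim\dist_{m-1}\big(\sum_{j\in U}p_jf_j,W\big)$ for all $p\in\cP_1^U$.
\end{lemma}
\begin{proof}
Suppose that for every $i\in U$ there is a tuple whose $i$th entry has norm $1$ and for which the distance is at most $\eps$. We derive a contradiction when $\eps$ is small enough. Combine these tuples with independent coefficients, uniform in $[-1,1]$. Each entry of the combination has norm below $1/2k$ with probability at most $1/2k$. So there is a single tuple $p$ with $\norm{p_j}\ge1/2k$ for all $j\in U$, whose distance is at most $k\eps$.

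By \eqref{eq:mod} with $t=2$, the series $p_jf_j/\norm{p_j}$ have dual polynomials $h_i\in\cP_{T_1}$ of moderate norm. Put $\cN_{ji}=f_j^{-1}h_i(\partial)(p_jf_j)$ and $s'=T_1+4$. Then $\cN$ has entries in $\cP_{s'}$. It is $\diag(\norm{p_j})$ times a matrix of moderate norm that equals $I$ at the origin. By Lemma~\ref{lem:inject}, $\norm{\cN c}\gtrsim\norm c$ for $c\in\cP_{S-s'}^U$.

Applying $\sum_ic_i(x)h_i(\partial)$ to $\sum_jp_jf_j$, we get
\[
\dist_{T_2}\Big(\sum_{j\in U}(\cN c)_jf_j,\ Z_S+\sum_{\phi\in Y_0}\cP_Se^\phi\Big)\lesssim\eps\norm c.
\]
Let $\Phi$ send $p'\in\cP_S^U$ to $\sum_jp'_jf_j$, truncated at degree $T_2$ and projected orthogonally to the truncation of $Z_S$. By \eqref{eq:mod}, all its singular values are $\gtrsim1$. Let $Z$ be the projection of $\sum_{\phi\in Y_0}\cP_Se^\phi$. For small enough $\eps$, Lemma~\ref{lem:count} applies with $\beta=1$ and $bs'/S=1/4$. It gives $|Y_0|\ge\frac34|U|$, contradicting Lemma~\ref{lem:few}.
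\end{proof}

\begin{lemma}\label{lem:round}
Some $\phi\in Y$ passes the test in Step 2(b). Every $\phi$ that passes is within $2\kappa$ of $\phi_j$ for some $j\in U$.
\end{lemma}
\begin{proof}
Suppose that $\phi$ is farther than $2\kappa$ from every $\phi_j$ with $j\in U$. The net points nearest to these $\phi_j$ are in $Y$ and are farther than $\kappa$ from $\phi$. By \eqref{eq:found} with $n=2$, the distance in the test is $O^*(\kappa^3)$, so $\phi$ fails.

For existence, take $i$ from Lemma~\ref{lem:standout}, and let $\phi\in Y$ be the net point nearest to $\phi_i$. By Lemma~\ref{lem:few}, each $\phi'\in Y$ has an expansion
\begin{equation}\label{eq:expand}
e^{\phi'}=\sum_{j\in U}c_j(\phi')f_j+z+E,\qquad z\in\mathrm{span}\{e^{\phi''}:\phi''\in Y_0\},\quad\norm E_m\le\kappa^2.
\end{equation}
For each $a\in[b]$, the operator $\partial_a-(\partial_a\phi')$ annihilates the left side and maps $z$ into $W$. Hence
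\[
\dist_{m-1}\Big(\sum_{j\in U}c_j(\phi')\,\partial_a(\phi_j-\phi')\,f_j,\ W\Big)\lesssim\kappa^2.
\]
By the choice of $i$, this gives $|c_i(\phi')|\,\norm{\phi_i-\phi'}\lesssim\kappa^2$. In particular, $|c_i(\phi')|\lesssim\kappa$ whenever $\norm{\phi'-\phi}>\kappa$.

Now suppose that the distance in the test for $\phi$ is at most $2\kappa^2$, and is attained with convex weights $\nu(\phi')$. Put $\bar c_j=\sum_{\phi'}\nu(\phi')c_j(\phi')$. By \eqref{eq:found} and \eqref{eq:expand}, the series $\sum_{j\in U}(w_j-\bar c_j)f_j$ is within $O^*(\kappa^2)$ of $W$ in $\norm\cdot_m$. Using the choice of $i$ again, we get $w_i\le|\bar c_i|+O^*(\kappa^2)\lesssim\kappa$. This contradicts $w_i\ge\wmin$.
\end{proof}

\subsection{Boosting the Accuracy: Proof of Theorem~\ref{thm:main}}\label{sec:finish}

The quantities estimated in Step 1 are moderate in number and have moderate variance. By Chebyshev's inequality, $O^*(\eta^{-2}\delta^{-2})$ samples suffice with probability $0.999$. By Lemma~\ref{lem:round}, Step 2 preserves the invariant, and it ends with $\eps:=\max_j\norm{\hat\phi_j-\phi_j}\le2\kappa$.

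A Newton step finds the tuple $\hat p\in\cP_2^k$ minimizing $\norm{\hat F-\sum_j\hat p_je^{\hat\phi_j}}_{T_1}$, and adds $\hat p_j/\hat p_j(0)-1$ to $\hat\phi_j$. Up to degree $T_1$,
\[
\hat F=\sum_jw_j(1+\phi_j-\hat\phi_j)e^{\hat\phi_j}+O^*(\eps^2+\eta\delta).
\]
So \eqref{eq:indep}, applied to the $e^{\hat\phi_j}$, gives $\hat p_j=w_j(1+\phi_j-\hat\phi_j)+O^*(\eps^2+\eta\delta)$. The new error is therefore $O^*(\eps^2+\eta\delta)$. After $O(\log(1/\eta\delta))$ steps it is $O^*(\eta\delta)$.

It remains to return to $\R^d$. Differentiating $\sum_jw_je^{q_j(y)}$ and then setting $y=Bx$ shows that $F_u=\sum_jw_jp_{j,u}f_j$. Here $p_{j,u}\in\cP_2$ has moderate norm, and $p_{j,u}(0)$ is the expectation of $u$ under the $j$th component. The same least squares problem, with $\hat F_u$ in place of $\hat F$, thus gives $w_jp_{j,u}(0)$ up to $O^*(\eta\delta)$. As $u$ varies, these numbers are $w_j$ and the entries of $w_j\mu_j$ and $w_j(\Sigma_j+\mu_j\mu_j^T)$. We obtain all the parameters with error $O^*(\eta\delta)$, which is at most $\delta$. Since $1/\eta$ is moderate, the total cost is a moderate multiple of $\delta^{-2}$.\qed

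\section{Robust Independence of the Components}\label{sec:indep}

We derive Proposition~\ref{prop:indep} from two lemmas. The first says that, far from the origin, an operator of low order can single out any one component, even after the components have been multiplied by polynomials of very high degree.

\begin{lemma}[Isolating a component]\label{lem:isolate}
Let $D$ and $1/\rho$ be moderate, with $\rho\le1$. There is a moderate $\tau\ge1$, depending only on $D$, $\rho$ and $\Lambda$, with the following property. Let $u_1,\dots,u_k$ be nonzero real polynomials on $\R^d$ of degree at most $D$, and let $y_0\in\R^d$ have norm at most $1/\rho$. Put $\psi_j(y)=u_j(y)e^{q_j(\tau y)}$. Then there are a point $y_1\in\R^d$ within distance $\rho$ of $y_0$, and differential operators $L_1,\dots,L_k$ of order at most $\Lambda^3$ with moderate constant coefficients, such that
\[
(L_i\psi_j)(y_1)=\I[i=j]\,\psi_j(y_1)\qquad\text{for all }i,j\in[k].
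\]
\end{lemma}

The second is a weak form of the proposition, in which only a fraction of the singular values are large. It is essential that this fraction does not depend on $S$.

\begin{lemma}[Partial independence]\label{lem:partial}
Let $\Lambda^{12}\le S\le\Lambda^{O(1)}$ and $T=S^4$. With probability at least $0.9995$ over $B$, the following holds for every nonempty $H\subseteq[k]$. The map $\Phi_H:\cP_S^H\to\cP_T$ that sends $p$ to the truncation of $\sum_{j\in H}p_jf_j$ has at least $\Lambda^{-7}|H|\dim\cP_S$ singular values that are $\gtrsim1$.
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:indep}}

Put $S=s\Lambda^{12}$, $T=S^4=T(s)$ and $s'=s+2\Lambda^3$. Let $M(B):\cP_s^k\to\cP_T$ send $p$ to the truncation of $\sum_jp_j(x)e^{q_j(Bx)}$. We must show that, for small enough $\eta$, its least singular value exceeds $\eta$ with probability $0.999$.

\paragraph{A family of relations.}
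Let $\xi\in\cP_s^k$ and $v\in\R^b$ be standard Gaussian vectors, independent of $B$ and of each other. Define
\[
p(B)=\adj\big(\eta^2I+M(B)^TM(B)\big)\,\xi\ \in\cP_s^k,
\]
where $\adj$ is the adjugate. This is a polynomial in $B$, and its degree has a moderate bound $D$ that does not depend on $\eta$. By Lemma~\ref{lem:steady}, (S4) and Lemma~\ref{lem:partial}, there is a moderate $1/\rho$ such that, for any fixed $\tau\ge1$ and $\eta>0$, the following all hold with probability at least $0.999$.
\begin{enumerate}
\item[(a)] The numbers $\norm B,\norm\xi,\norm v,1/\norm v$ and $1/|\iprod{\xi,e}|$ are moderate. Here $e$ is a unit vector minimizing $\norm{M(B)e}$.
\item[(b)] The maps $M(\cdot)p(\cdot)$, $p_j(\cdot)$ and $p_j(\cdot)(\tau v)$, for $j\in[k]$, are $\rho$-steady at $B$.
\item[(c)] $|p_j(B)(\tau v)|\gtrsim\norm{p_j(B)}>0$ for all $j$.
\item[(d)] The conclusion of Lemma~\ref{lem:partial} holds at every real matrix within distance $\rho$ of $B$.
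\end{enumerate}
For (d), we decrease $\rho$ if necessary, and use that $\Phi_H$ has a moderate Lipschitz constant near $B$. None of these bounds depends on $\tau$ or $\eta$.

Choose $\rho'\le1$, with $1/\rho'$ moderate, so that (a) implies $\rho'\le\rho\norm v/8$ and $\norm{Bv}\le1/\rho'$. Fix the number $\tau$ given by Lemma~\ref{lem:isolate} for $D$ and $\rho'$. From here on, hidden factors may depend on $\tau$.

Assume (a)--(d), and suppose that $\norm{M(B)e}\le\eta$. We will reach a contradiction. The vector $p(B)$ is a positive multiple of $p'=(\eta^2I+M^TM)^{-1}\xi$, which satisfies $\norm{Mp'}\le\norm\xi/2\eta$ and $\norm{p'}\ge|\iprod{\xi,e}|/2\eta^2$. Rescale $p(\cdot)$ by a constant so that the numbers $a_j=\norm{p_j(B)}$ have maximum $1$. Then
\begin{equation}\label{eq:rel}
\norm{M(B)p(B)}\lesssim\eta.
\end{equation}

\paragraph{Differentiating the family.}
For $y\in\R^d$, let $B_y=B+(y-Bv)v^T/\norm v^2$, so that $B_yv=y$. Apply Lemma~\ref{lem:isolate} with $u_j(y)=p_j(B_y)(\tau v)$ and $y_0=Bv$. The matrix $B'=B_{y_1}$ is within $\rho/8$ of $B$. Write $f'_j(x)=e^{q_j(B'x)}$, and define $\cN_{ji}$ by
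\[
L_i\Big(p_j(B_y)(x)\,e^{q_j(B_yx)}\Big)\Big|_{y=y_1}=\cN_{ji}(x)\,f'_j(x),
\]
where $L_i$ acts on $y$. Each derivative in $y$ raises the degree in $x$ by at most $2$, so $\cN_{ji}\in\cP_{s'}$. We have
\begin{equation}\label{eq:N}
\norm{\cN_{ji}}\lesssim a_j,\qquad\cN_{ji}(\tau v)=\I[i=j]\,u_j(y_1),\qquad|u_j(y_1)|\gtrsim a_j.
\end{equation}
The first of these follows from (b) and (S2), and the second from Lemma~\ref{lem:isolate}. The third follows from (b), (c) and (S1). Moreover, (S2) applied to $M(\cdot)p(\cdot)$, together with \eqref{eq:rel}, gives
\begin{equation}\label{eq:many}
\Big\|\sum_{j=1}^k\cN_{ji}f'_j\Big\|_T\lesssim\eta\qquad\text{for all }i.
\end{equation}

\paragraph{Growth of the support.}
For $0<\theta\le1$, let $H_\theta=\{j:a_j\ge\theta\}$, which is nonempty. We claim that there is a moderate $K_1$ such that
\begin{equation}\label{eq:growth}
|H_{\theta/K_1}|\ge\big(1+\tfrac12\Lambda^{-7}\big)|H_\theta|\qquad\text{whenever }\theta/K_1\ge\eta.
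\end{equation}
Write $H=H_\theta$ and $H'=H_{\theta/K_1}$, and let $\cN_H$ be the $H\times H$ submatrix of $\cN$. Divide its $j$th row by $u_j(y_1)$ and apply Lemma~\ref{lem:inject} at the point $\tau v$. By \eqref{eq:N}, this gives $\norm{\cN_Hc}\gtrsim\theta\norm c$ for $c\in\cP_{S-s'}^H$.

Now multiply the series in \eqref{eq:many} by $c_i$ and sum over $i\in H$. The terms with $j\notin H'$ have total norm $\lesssim(\theta/K_1)\norm c$. The terms with $j\in H'\setminus H$ lie in $Z=\sum_{j\in H'\setminus H}\cP_Sf'_j$. So, with $\Phi_H$ taken at $B'$,
\[
\dist_T\big(\Phi_H(\cN_Hc),Z\big)\lesssim(\theta/K_1)\norm c\lesssim\norm{\cN_Hc}/K_1.
\]
The hidden factors do not depend on $K_1$. If $K_1$ is large enough, (d) and Lemma~\ref{lem:count} give
\[
|H'\setminus H|\ge(\Lambda^{-7}-bs'/S)|H|\ge\tfrac12\Lambda^{-7}|H|.
\]
This proves \eqref{eq:growth}. If $\eta\le K_1^{-\Lambda^9}$, we can apply it $\Lambda^9$ times starting from $\theta=1$. This produces a subset of $[k]$ with more than $e^\Lambda\ge k$ elements, a contradiction.\qed

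\subsection{Isolating a Component: Proof of Lemma~\ref{lem:isolate}}

We build the operators in at most $\Lambda^3$ rounds, for all $i$ at once. We maintain a complex ball with real center, shared by all $i$. Initially it has center $y_0$ and radius $\rho$. For each $i$ we also maintain a differential operator with rational coefficients that are holomorphic on the ball. It sends $\psi_i$ to itself, and it sends each $\psi_j$ to $v_j(y)e^{q_j(\tau y)}$ for some real rational function $v_j$. Initially it is the identity.

Call $V=\{j\ne i:v_j\not\equiv0\}$ the set of survivors for $i$. If $V$ is nonempty, a round will remove at least $|V|/12r$ of its elements. So no survivors remain after $\lceil12r\log k\rceil+1\le\Lambda^3$ rounds.

\paragraph{Choosing a point.}
Fix $i$ with $V\ne\emptyset$. Consider the $V\times[d]$ matrices $A^0$ and $A$ with rows
\[
A^0_j(y)=\mu_j-\mu_i+\tau(\Sigma_j-\Sigma_i)y,\qquad
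A_j(y)=A^0_j(y)+\frac1\tau\Big(\frac{\nabla v_j}{v_j}-\frac{\nabla v_i}{v_i}\Big).
\]
Let $n=\max\{1,\lceil|V|/r\rceil-1\}$, so that $n\ge|V|/2r$. At some point of the unit ball, some $n\times n$ minor of $A^0$ has absolute value at least $e^{-O(\Lambda n)}$. For $n=1$, this follows from condition (ii) by considering $y=0$ and the points $y=e_a/\tau$. For $n>1$, the set $V$ contains $n+1$ indices from one group. Subtracting $\mu_i$ is a rank-one change, so $A^0(0)$ has $n$ singular values of size at least $\sigma'$, and the Cauchy--Binet formula gives the minor.

Suppose that the numerators and denominators of the $v_j$ have degree at most $D'$. Let $Q$ be the product of the denominators of the rows of $A$. Let $\pi$ be the polynomial map whose entries are
\[
Q\cdot\tau^{|I|/2}\det A_{I,J}\qquad(I\subseteq V,\ J\subseteq[d],\ |I|=|J|),
\]
where the empty determinant is $1$. It has degree at most $5kD'$, and at most $2^{k+d}$ entries.

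Apply Lemma~\ref{lem:steady} to a uniform point in a real cube around the center of the ball, with side length $1/d$ times its radius. By a union bound over all $i$, there is a point $y'$ at which the following are all $\rho_1$-steady and nonzero: the map $\pi$, the vector of $n\times n$ minors of $A^0$, and each numerator and denominator of $v_j$ for $j\in V\cup\{i\}$. Here $\rho_1$ is the current radius divided by a moderate number, and we take it to be at most a quarter of that radius. The new ball has center $y'$ and radius $\rho_1/8$.

We will see that $D'$ grows by a factor of at most $6k$ per round. So $D'$ and $1/\rho_1$ remain moderate, with bounds \emph{independent of $\tau$}. By (S2) and (S3), there is therefore a moderate $K\ge2kd$, independent of $\tau$ and valid for all rounds, such that
\begin{equation}\label{eq:K}
\norm{A(y')-A^0(y')}\le K/\tau,\qquad\norm{A^0(y')}\le K\tau,\qquad\prod_{l=1}^n\varsigma_l\ge K^{-n}.
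\end{equation}
Here $\varsigma_1\ge\varsigma_2\ge\cdots$ are the singular values of $A^0(y')$. We set $\tau=K^{100}$.

\paragraph{Choosing the survivors to remove.}
Let $n_1$ of the values $\varsigma_1,\dots,\varsigma_n$ be at least $\tau^{-1/4}$. By \eqref{eq:K}, $-n\le101n_1-25(n-n_1)$, so $n_1\ge n/6$.

Following the maximal volume principle~\cite{GT01}, choose $(I,J)$ to index a largest entry of $\pi(y')$ in absolute value. The entries of the Schur complement of $A_{I,J}(y')$ in $A(y')$ are ratios of a minor of size $|I|+1$ to $\det A_{I,J}(y')$. So they are at most $\tau^{-1/2}$ in absolute value. Hence $A^0(y')$ is within $K\tau^{-1/2}+K/\tau<\tau^{-1/4}$ of a matrix of rank $|I|$. It follows that
\[
|I|\ge n_1\ge|V|/12r.
\]

\paragraph{Removing them.}
The entries of $A_{I,J}^{-1}$ are $\pm\tau^{1/2}$ times ratios of entries of $\pi$ to the chosen entry. By steadiness and (S1), they are holomorphic and at most $4\tau^{1/2}$ on the new ball. Let $a(y)$ be the vector field supported on the coordinates $J$ that is given by $a=-A_{I,J}^{-1}(1,\dots,1)^T$. Compose the current operator with
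\[
\psi\ \longmapsto\ \psi+\frac1\tau\,a\cdot\Big(\nabla\psi-\psi\,\frac{\nabla\psi_i}{\psi_i}\Big).
\]
This operator fixes $\psi_i$. For $j\in V$, it multiplies $v_je^{q_j(\tau y)}$ by $1+A_j\cdot a$, which is identically zero for $j\in I$. Each multiplier is a ratio of polynomials of degree at most $5kD'$, so the new degree bound is $6kD'$. By (S1) and (S2), the coefficients of the operator are holomorphic and moderately bounded on the new ball. This completes the round.

Let $y_1$ be the center of the last ball. The operator for $i$ is a product of at most $\Lambda^3$ first-order factors, whose coefficients are holomorphic and moderately bounded on this ball. By Cauchy's estimates, its coefficients at $y_1$ are moderate. Let $L_i$ be the operator obtained by freezing them there.\qed

\subsection{Partial Independence: Proof of Lemma~\ref{lem:partial}}

Let $\vartheta=(\vartheta_1,\dots,\vartheta_n)$ be any tuple of $n\le k$ real quadratics, and put $Z_\vartheta=\sum_l\cP_Se^{\vartheta_l}$. We will show that, for all $\vartheta$ simultaneously, few of the spaces $\cP_Sf_j$ come close to $Z_\vartheta$.

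Let $\cH_\vartheta$ be the space of complex polynomials $h$ of degree at most $T-2S$ such that
\begin{equation}\label{eq:H}
[hh',\ z(x)z'(\im x)]=0\qquad\text{for all }h'\in\cP_{2S}\text{ and }z,z'\in Z_\vartheta.
\end{equation}
This imposes at most $k^2(S+1)^{2b}(2S+1)^b\le(12e^2S^3)^b$ linear conditions on at least $(S^4/2b)^b$ unknowns. So $\cH_\vartheta\ne0$. Put $\omega=1+\im$. Call a vector $g\in\R^b$ \emph{bad for $\vartheta$} if $|h(\omega g)|<1/K_0$ for every $h\in\cH_\vartheta$ of norm $1$. The moderate number $K_0$ is chosen below.

\paragraph{Few projected means are bad.}
Let $g_j=B^T\mu_j$, and consider one group. The Gram matrix of its means is at least $\sigma'^2I$. So we may write $g_j=\bar g_j+\sigma'\gamma_j$, where the $\gamma_j$ are independent standard Gaussian vectors, independent of all the $\bar g_j$. Condition on the $\bar g_j$, which have moderate norm except with probability $e^{-\Lambda^2}$. The $g_j$ are now independent. By (S4), applied to any unit element of $\cH_\vartheta$, we can choose $K_0$ so that each $g_j$ is bad for each fixed $\vartheta$ with probability at most $1/2k$.

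Fix $n$ and any $2k$ points. We bound the number of subsets of these points that occur as the bad subset for some $\vartheta$. Write \eqref{eq:H} as $E_\vartheta h=0$, where the entries of $E_\vartheta$ are polynomials of degree at most $T$ in the coefficients of $\vartheta$. Write $h(\omega g)=e_g^*h$. Then $g$ is bad exactly when the projection of $e_g$ to $\ker E_\vartheta$ has norm less than $1/K_0$. The squared norm of this projection is the decreasing limit of $e_g^*(I+tE_\vartheta^*E_\vartheta)^{-1}e_g$ as $t\to\infty$. So on a finite set of points, and for large $t$, badness is equivalent to
\[
e_g^*(I+tE_\vartheta^*E_\vartheta)^{-1}e_g<K_0^{-2}.
\]
After multiplying by the positive determinant, this is a polynomial inequality in the at most $nb^2+1$ real variables $(\vartheta,t)$. Its degree is at most $(2T+1)\dim\cP_T\le e^{\Lambda^2}$. By Fact~\ref{fact:warren}, at most $\exp(2(n+1)\Lambda^4)$ subsets occur.

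We now use the double sampling argument of~\cite{HW87}. Take an independent copy $g'_j$ of each $g_j$. If some $\vartheta$ has more than $N=(n+1)\Lambda^5$ bad points $g_j$, then with conditional probability at least $1/2$ it has no bad point $g'_j$. Given the unordered pairs $\{g_j,g'_j\}$, a fixed set of more than $N$ of these points avoids all the copies with probability at most $2^{-N}$. So the probability that such a $\vartheta$ exists is at most
\[
2\exp(2(n+1)\Lambda^4)\,2^{-N}\le e^{-\Lambda^2}.
\]
Take a union bound over $n$ and over the at most $r\le\Lambda$ groups. With probability at least $0.9995$, we have $\norm B\le e^\Lambda$, and every $n$-tuple $\vartheta$ has at most $(n+1)\Lambda^6$ bad points among $g_1,\dots,g_k$. Assume this from now on.

\paragraph{The other components are far from $Z_\vartheta$.}
We claim that if $g=g_j$ is not bad for $\vartheta$, then
\begin{equation}\label{eq:far}
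\dist_T(pf_j,Z_\vartheta)\gtrsim\norm p\qquad\text{for all }p\in\cP_S.
\end{equation}
Let $\norm p=1$, and let $z\in Z_\vartheta$ be a nearest point, at distance $\eps$. Then $\norm z_T\le\norm{pf_j}_T\lesssim1$. Put $P(x)=p(x)p(\im x)$. By (S4), $\norm P\gtrsim1$. The quadratic terms cancel in $f_j(x)f_j(\im x)=e^{\omega\iprod{g,x}}$, so
\begin{equation}\label{eq:prod}
\big\|Pe^{\omega\iprod{g,x}}-z(x)z(\im x)\big\|_T\lesssim\eps.
\end{equation}

Take a unit $h\in\cH_\vartheta$ with $|h(\omega g)|\ge1/K_0$. Let $\bar P$ be $P$ with conjugated coefficients, and let $h'$ be the Taylor polynomial of degree $2S$ of $\bar P(x-\omega g)/h(x)$ at $x=\omega g$. It has moderate norm. The product $hh'$ has degree at most $T$, and agrees with $\bar P(x-\omega g)$ to order $2S$ at $\omega g$. Therefore
\[
[hh',\ Pe^{\omega\iprod{g,x}}]=\big(P(\partial)(hh')\big)(\omega g)=\sum_\alpha\alpha!\,|P_\alpha|^2\gtrsim1.
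\]
By \eqref{eq:H}, which extends to complex $h'$ by linearity, and by \eqref{eq:prod}, the left side is $O^*(\eps)$. This proves \eqref{eq:far}.

\paragraph{Counting singular values.}
Given $H$, choose $j_1\in H$ arbitrarily. Multiplying by $1/f_{j_1}$ shows that $\norm{pf_{j_1}}_T\gtrsim\norm p$. Suppose that $j_1,\dots,j_n$ have been chosen and that $|H|>(n+1)\Lambda^6$. Then choose $j_{n+1}\in H$ whose projected mean is not bad for $(\phi_{j_1},\dots,\phi_{j_n})$. By \eqref{eq:far}, it is a new index. The process stops with $n\ge|H|/2\Lambda^6$.

Restrict $\Phi_H$ to these $n$ blocks. There is a moderate $K$ such that all its singular values are at most $K$ and, by \eqref{eq:far} and Gram--Schmidt, their product is at least $K^{-n\dim\cP_S}$. So at least half of them are at least $K^{-3}$. Since $n/2\ge\Lambda^{-7}|H|$, the lemma follows.\qed

\appendix
\section{Proof of Lemma~\ref{lem:steady}}\label{app:steady}

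Let $P$ be a real polynomial of degree at most $E$, and fix all coordinates except the $a$th. If $z_a$ is at distance at least $E/\lambda$ from the real part of every root, then $|\partial_aP|\le\lambda|P|$. Hence
\[
\Pr\big[|\partial_aP(z)|>\lambda|P(z)|\big]\le\frac{2E^2}{\lambda\rho_0}.
\]
If two vectors satisfy $\norm{u'}>\lambda\norm u$, then a standard Gaussian vector $\xi$ satisfies $|\iprod{\xi,u'}|>\lambda|\iprod{\xi,u}|$ with probability at least $1/2$. Indeed, the difference of the squares is a quadratic form in $\xi$ of rank at most $2$ and positive trace. So the same bound, multiplied by $2$, holds for vector-valued $P$ in the Euclidean norm.

Let $p=\lceil\log_22n\rceil$. Let $P$ be the entrywise $p$th power of $\pi$, which has degree at most $E=Dp$. Apply the bound to each tensor $\nabla^tP$ with $t<E$ and to each coordinate, with $\lambda=4NE^3/\gamma\rho_0$. With probability at least $1-\gamma$,
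\[
\norm{\nabla^tP(z)}\le(\sqrt N\lambda)^t\norm{P(z)}\qquad\text{for all }t.
\]
Taylor's formula then gives $\norm{P(z')}\le2\norm{P(z)}$ for all complex $z'$ with $\norm{z'-z}\le1/(2N\lambda)=\rho$. It follows that $\norm{\pi(z')}_\infty\le(2\sqrt n)^{1/p}\norm{\pi(z)}_\infty\le2\norm{\pi(z)}_\infty$.\qed

\begin{thebibliography}{99}\small

\bibitem{ABGRV14} J.~Anderson, M.~Belkin, N.~Goyal, L.~Rademacher, and J.~Voss. The more, the merrier: the blessing of dimensionality for learning large Gaussian mixtures. In \emph{COLT}, 2014.

\bibitem{BHKX22} M.~Bafna, J.-T.~Hsieh, P.~K.~Kothari, and J.~Xu. Polynomial-time power-sum decomposition of polynomials. In \emph{FOCS}, 2022.

\bibitem{BS10} M.~Belkin and K.~Sinha. Polynomial learning of distribution families. In \emph{FOCS}, 2010.

\bibitem{BCMV14} A.~Bhaskara, M.~Charikar, A.~Moitra, and A.~Vijayaraghavan. Smoothed analysis of tensor decompositions. In \emph{STOC}, 2014.

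\bibitem{BV08} S.~C.~Brubaker and S.~Vempala. Isotropic PCA and affine-invariant clustering. In \emph{FOCS}, 2008.

\bibitem{BRST21} J.~Bruna, O.~Regev, M.~J.~Song, and Y.~Tang. Continuous LWE. In \emph{STOC}, 2021.

\bibitem{BS23} R.-D.~Buhai and D.~Steurer. Beyond parallel pancakes: quasi-polynomial time guarantees for non-spherical Gaussian mixtures. In \emph{COLT}, 2023.

\bibitem{Das99} S.~Dasgupta. Learning mixtures of Gaussians. In \emph{FOCS}, 1999.

\bibitem{DK20} I.~Diakonikolas and D.~M.~Kane. Small covers for near-zero sets of polynomials and learning latent variable models. In \emph{FOCS}, 2020.

\bibitem{DK24} I.~Diakonikolas and D.~M.~Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669, 2024.

\bibitem{DKS17} I.~Diakonikolas, D.~M.~Kane, and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017.

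\bibitem{DKS18} I.~Diakonikolas, D.~M.~Kane, and A.~Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. In \emph{STOC}, 2018.

\bibitem{DD26} T.~N.~Do and H.~Q.~Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890, 2026.

\bibitem{GKS20} A.~Garg, N.~Kayal, and C.~Saha. Learning sums of powers of low-degree polynomials in the non-degenerate case. In \emph{FOCS}, 2020.

\bibitem{GHK15} R.~Ge, Q.~Huang, and S.~M.~Kakade. Learning mixtures of Gaussians in high dimensions. In \emph{STOC}, 2015.

\bibitem{GT01} S.~A.~Goreinov and E.~E.~Tyrtyshnikov. The maximal-volume concept in approximation by low-rank matrices. \emph{Contemporary Mathematics}, 280, 2001.

\bibitem{HW87} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range queries. \emph{Discrete \& Computational Geometry}, 2, 1987.

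\bibitem{HL18} S.~B.~Hopkins and J.~Li. Mixture models, robustness, and sum of squares proofs. In \emph{STOC}, 2018.

\bibitem{HK13} D.~Hsu and S.~M.~Kakade. Learning mixtures of spherical Gaussians: moment methods and spectral decompositions. In \emph{ITCS}, 2013.

\bibitem{Kan14} D.~M.~Kane. The correct exponent for the Gotsman--Linial conjecture. \emph{Computational Complexity}, 23, 2014.

\bibitem{Kay12} N.~Kayal. An exponential lower bound for the sum of powers of bounded degree polynomials. \emph{ECCC}, TR12-081, 2012.

\bibitem{KSS18} P.~K.~Kothari, J.~Steinhardt, and D.~Steurer. Robust moment estimation and improved clustering via sum of squares. In \emph{STOC}, 2018.

\bibitem{Lip88} L.~Lipshitz. The diagonal of a D-finite power series is D-finite. \emph{Journal of Algebra}, 113, 1988.

\bibitem{LL22} A.~Liu and J.~Li. Clustering mixtures with almost optimal separation in polynomial time. In \emph{STOC}, 2022.

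\bibitem{MV10} A.~Moitra and G.~Valiant. Settling the polynomial learnability of mixtures of Gaussians. In \emph{FOCS}, 2010.

\bibitem{PR93} R.~Pollack and M.-F.~Roy. On the number of cells defined by a set of polynomials. \emph{C. R. Acad. Sci. Paris}, 316, 1993.

\bibitem{RV17} O.~Regev and A.~Vijayaraghavan. On learning mixtures of well-separated Gaussians. In \emph{FOCS}, 2017. arXiv:1710.11592.

\bibitem{VW04} S.~Vempala and G.~Wang. A spectral algorithm for learning mixture models. \emph{Journal of Computer and System Sciences}, 68, 2004.

\bibitem{War68} H.~E.~Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Transactions of the AMS}, 133, 1968.

\end{thebibliography}

\end{document}
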